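\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RE{\mathbb R}
\def\CO{\mathbb C}
\def\QQ{\mathbb Q}
\def\HH{\mathsf H}
\def\rr{\mathsf r}
\def\tc{\mathsf t}
\def\am{\mathsf a}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\td}{\operatorname{trdeg}}

\title[$N$ particles with delta potentials]{The semi-classical limit of $N$ particles with delta potentials: mixing and quantum ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

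\begin{document}

\begin{abstract}
We study a mixture of two or more species of bosons or fermions on the line, with any number of particles, held in harmonic traps and interacting through delta potentials of strength proportional to $\hbar$. The species have different masses, and their trap frequencies satisfy no homogeneous quadratic relation over $\QQ$. We prove that, as $\hbar\to0$, a coherent state evolves into a superposition of Gaussian states carried by branching classical trajectories, and that different branches almost never meet again in phase space. The second fact is deduced from the Ax--Schanuel theorem. The classical limit is therefore a Markov process, and we prove that it is mixing for all non-zero couplings between the species. It follows that the gas thermalizes and is quantum ergodic: almost all eigenfunctions are microcanonically distributed. No ergodicity hypothesis is made. One impurity is enough to produce these effects in a trapped Lieb--Liniger gas.
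\end{abstract}

\maketitle

\begin{footnotesize}
\emph{Keywords: Semiclassical dynamics; delta interactions; coherent states; quantum ergodicity; thermalization.}

\emph{MSC 2020: 81Q20; 81Q50; 37A25; 11J91.}
\end{footnotesize}

\section{Introduction}

For smooth potentials, the semi-classical evolution of Gaussian states has long been understood. Given $z=(q,p)\in\RE^{2N}$ and a complex symmetric matrix $M$ with $\Im M>0$, let
\[
\psi_{z,M}(x):=\frac{(\det\Im M)^{1/4}}{(\pi\hbar)^{N/4}}\exp\Big(\frac i\hbar\,p\cdot(x-q)+\frac i{2\hbar}\,(x-q)\cdot M(x-q)\Big),\qquad\psi_z:=\psi_{z,iI}\,.
\]
Up to a phase and an error vanishing with $\hbar$, the Schr\"odinger group maps $\psi_{z,M}$ to a Gaussian state centred on the classical trajectory of $z$ \cite{Hag}. If the classical flow is ergodic, almost all eigenfunctions are equidistributed on the energy shells \cite{Shn,Zel1,CdV1,HMR,ZZ}. For interacting particles, this conclusion is the semi-classical form of the eigenstate thermalization hypothesis \cite{Deu,Sre}. Classical ergodicity, however, is rarely known for such systems. The main example is the gas of hard balls \cite{Sim}.

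Delta potentials behave differently. Cacciapuoti, Fermi and Posilicano \cite{CFP1} considered one particle and one potential $\alpha\delta_0$. They showed that a coherent state with velocity $v$ splits into a reflected and a transmitted part, with amplitudes
\begin{equation}\label{rt}
\rr=-\frac{g}{g-i|v|}\,,\qquad\tc=1+\rr\,,\qquad g:=\alpha/\hbar\,,
\end{equation}
and they described this splitting through a self-adjoint extension of the classical Liouville operator. The same programme is carried out in \cite{CFP2,CFP3} for a star graph and for a delta-prime potential. In all these models there is at most one collision.

Here we consider a confined gas, where collisions go on forever. We determine its classical limit, and we show that the splitting \eqref{rt} makes the gas ergodic, although the motion between collisions is integrable.

Take $S\ge2$ species, with $N_s\ge1$ particles of species $s$, and put $N:=\sum_sN_s$. Each species is either bosonic or fermionic. The mass $m_j$ and the trap frequency $\omega_j$ of particle $j$ depend only on its species, and $\Omega_s$ denotes the frequency of species $s$. The couplings $g_{jk}=g_{kj}\in\RE$ depend only on the species of $j$ and $k$. Let
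\[
h(z):=\sum_{j=1}^N\Big(\frac{p_j^2}{2m_j}+\frac12\,m_j\omega_j^2q_j^2\Big),
\]
let $\Phi^t$ be the flow of $h$, and let $\HH_0$ be its quantization. The Hamiltonian is the sum of quadratic forms
\begin{equation}\label{H}
\HH:=\HH_0+\hbar\sum_{j<k}g_{jk}\,\delta(x_j-x_k)\,,\qquad U_t:=e^{-it\HH/\hbar}\,.
\end{equation}
The couplings $g_{jk}$ are kept fixed as $\hbar\to0$, so that both amplitudes in \eqref{rt} stay of order one. By scaling, this is the regime where $\hbar=1$, the couplings are large, and the energy is comparable to their square. We assume throughout:
\begin{itemize}
\item[(A1)] different species have different masses, and $g_{jk}\ne0$ whenever $j$ and $k$ belong to different species;
\item[(A2)] the products $\Omega_s\Omega_{s'}$, $s\le s'$, are linearly independent over $\QQ$.
\end{itemize}
Almost all frequencies satisfy (A2). For two species it says that $\Omega_1/\Omega_2$ is neither rational nor a quadratic irrational. The couplings may have either sign, and those within a species are arbitrary.

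Let $G$ be the group of permutations that preserve the species. Let $\Pi$ be the projector of $L^2(\RE^N)$ onto the space $\mathscr H$ of wave functions with the prescribed statistics. To a Gaussian state $\psi$ we associate $\Psi:=|G|^{1/2}\,\Pi\psi$, keeping the same subscripts.

We now describe the classical motion. The sets $\Sigma_{jk}:=\{z\,|\,q_j=q_k\}$ are called \emph{walls}. A \emph{branch} of duration $t$ is a path $\gamma:[0,t]\to\RE^{2N}$ which follows $\Phi$ away from the walls and meets them finitely many times, all in $(0,t)$. At each of these \emph{collisions} only one pair $j,k$ meets, and its relative velocity $v$ is not zero. The pair is then either \emph{transmitted}, so that the path goes on along $\Phi$, or \emph{reflected} elastically. Reflection is allowed only for particles of different species.

The amplitude $\am_\gamma$ is a product with one factor for each collision, computed from \eqref{rt} with $g=g_{jk}$. For different species the factor is $\tc$ or $\rr$, according to the choice made. For identical particles it is the unimodular number $\tc\pm\rr$, with $+$ for bosons and $-$ for fermions. Let $\Gamma_t(z)$ be the set of branches of duration $t$ starting at $z$, let $\Gamma_t^n(z)$ be the subset of those with at most $n$ collisions, and put $z_\gamma:=\gamma(t)$.

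For one particle and one wall, without a trap, the map $f\mapsto\sum_\gamma\am_\gamma f(z_\gamma)$ is the unitary group of \cite{CFP1}. We shall also use
\begin{equation}\label{P}
(P_tf)(z):=\sum_{\gamma\in\Gamma_t(z)}|\am_\gamma|^2\,f(z_\gamma)\,.
\end{equation}
In Subsection \ref{ss:coll} we transport $\psi_z$ along each branch and obtain a Gaussian state $\psi_\gamma=e^{i\sigma_\gamma}\psi_{z_\gamma,M_\gamma}$, with $\sigma_\gamma$ real and $M_\gamma$ independent of $\hbar$. In Subsection \ref{ss:p1} we prove the following.

\begin{theorem}\label{t:1}
Let $t>0$. For almost every $z$, one has $\sum_{\gamma\in\Gamma_t(z)}|\am_\gamma|^2=1$, and $z_{\gamma'}\notin Gz_\gamma$ for any two different branches $\gamma,\gamma'\in\Gamma_t(z)$. Moreover, for every compact $K\subset\RE^{2N}$,
\begin{equation}\label{main1}
\lim_{n\to\infty}\ \limsup_{\hbar\to0}\int_K\Big\|U_t\Psi_z-\sum_{\gamma\in\Gamma_t^n(z)}\am_\gamma\Psi_\gamma\Big\|^2dz=0\,.
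\end{equation}
\end{theorem}

Thus different branches do not interfere, and observables evolve by the Markov semigroup \eqref{P}. We quantize them by
\[
\Op(f):=(2\pi\hbar)^{-N}\int f(z)\,|\psi_z\rangle\langle\psi_z|\,dz\,.
\]
For $f\in C_c^\infty$ this differs from the Weyl quantization by $O(\hbar)$ in norm. Let $\bar f(E)$ be the average of $f$ on $\{h=E\}$ for the Liouville measure. The next result is proved in Subsection \ref{ss:pc}.

\begin{corollary}\label{c:1}
Let $f\in C_c(\RE^{2N})$ be $G$-invariant, and set $f_t^\hbar(z):=\langle U_t\Psi_z,\Op(f)\,U_t\Psi_z\rangle$. Then $f_t^\hbar\to P_tf$ in $L^1_{\rm loc}$ as $\hbar\to0$, for every $t>0$. For every $\rho\in L^1(\RE^{2N})$ and every compact $K$,
\begin{gather}
\lim_{t\to\infty}\ \lim_{\hbar\to0}\int\rho(z)\,f_t^\hbar(z)\,dz=\int\rho(z)\,\bar f(h(z))\,dz\,,\label{therm1}\\
\lim_{T\to\infty}\ \lim_{\hbar\to0}\int_K\Big|\frac1T\int_0^Tf_t^\hbar(z)\,dt-\bar f(h(z))\Big|\,dz=0\,.\label{therm2}
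\end{gather}
\end{corollary}

So mixtures of coherent states relax to equilibrium, and most individual coherent states do so in time average. Our main result, proved in Subsection \ref{ss:p2}, concerns the eigenfunctions.

\begin{theorem}\label{t:2}
For each $\hbar$, let $(\phi_n)$ be any orthonormal basis of $\mathscr H$ with $\HH\phi_n=\lambda_n\phi_n$. Let $I\subset(0,\infty)$ be a compact interval of positive length. Then, as $\hbar\to0$,
\[
\mathcal N_\hbar:=\#\{n\,|\,\lambda_n\in I\}\sim\frac{\operatorname{vol}h^{-1}(I)}{|G|\,(2\pi\hbar)^N}\,,
\]
and for every $G$-invariant $f\in C_c(\RE^{2N})$,
\begin{equation}\label{QE}
\frac1{\mathcal N_\hbar}\sum_{\lambda_n\in I}\big|\langle\phi_n,\Op(f)\phi_n\rangle-\bar f(\lambda_n)\big|^2\longrightarrow0\,.
\end{equation}
Moreover, for every $\nu\in\RE$ and every choice of $\eta_\hbar\to0$,
\begin{equation}\label{QM}
\frac1{\mathcal N_\hbar}\sum_{\substack{n\ne l\\|\lambda_n-\lambda_l-\hbar\nu|\le\hbar\eta_\hbar}}\big|\langle\phi_n,\Op(f)\phi_l\rangle\big|^2\longrightarrow0\,.
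\end{equation}
\end{theorem}

Property \eqref{QE} is quantum ergodicity, and \eqref{QM} is quantum weak mixing in the sense of \cite{Zel2}. In particular, in almost every eigenstate of energy $E$ a particle has a phase-space density proportional to $(E-E_j)_+^{N-2}$, where $E_j$ is its own energy. For large $N$ this is the Maxwell--Boltzmann law at temperature $E/N$. Taking $S=2$ and $N_2=1$, we see that one impurity thermalizes a trapped Lieb--Liniger gas or a trapped ideal Fermi gas.

The closest earlier work is that of Jakobson, Safarov and Strohmaier \cite{JSS} on Laplacians whose metric jumps across a hypersurface. They prove quantum ergodicity under an ergodicity hypothesis on a ray-splitting dynamics. Colin de Verdi\`ere \cite{CdV2} discusses the associated Markov process and an example made of two glued discs. We owe to these papers the idea that splitting can replace classical chaos, and the identification of the obstacle: rays may \emph{recombine} and then interfere.

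This obstacle is real. With three delta potentials on a line, a particle can make a round trip in each of the two cells in either order, and both paths reach the same state at the same time. To our knowledge, Theorem \ref{t:2} is the first unconditional quantum ergodicity theorem for a many-body Hamiltonian with penetrable interactions.

The main new step is the proof that recombination does not occur in \eqref{H}. We use Ax's theorem on functional transcendence \cite{Ax} to treat the oscillator phases at the collision times as independent variables. We can then move one collision point to complex infinity and compare growth rates. Algebraic arguments on collision sequences were used for another purpose in \cite{SS}.

Some condition on the frequencies is needed: if they are all equal, the energy of the centre of mass is conserved and \eqref{QE} fails. We do not claim that (A2) is optimal. We also obtain no rates, no uniformity in $N$, and no statement about every single eigenfunction.

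\section{Branching perturbations of the free classical dynamics}

Put $v_j:=p_j/m_j$ and $\zeta_j:=q_j+iv_j/\omega_j$. The flow $\Phi^t$ multiplies $\zeta_j$ by $e^{-i\omega_jt}$, and particle $j$ has energy $E_j=\frac12m_j\omega_j^2|\zeta_j|^2$.

When we examine a reflection, we label the two particles $1$ and $2$, call $x$ their common position, and use primes for outgoing quantities. Then
\begin{equation}\label{refl}
v_1'=v_1+\mu_1(v_2-v_1)\,,\qquad v_2'=v_2+\mu_2(v_1-v_2)\,,
\end{equation}
where $\mu_1:=2m_2/(m_1+m_2)$ and $\mu_2:=2-\mu_1$. By (A1), $\mu_l\ne1$. With $A_l:=|\zeta_l|$, we have $v_l=\pm\omega_l(A_l^2-x^2)^{1/2}$ and
\[
E_1'-E_1=E_2-E_2'=\tfrac12\,\mu_1\mu_2\big(m_2v_2^2-m_1v_1^2+(m_1-m_2)\,v_1v_2\big)\,.
\]

\begin{remark}\label{r:nonconst}
Fix $A_1,A_2>0$ and regard $E_1'$ as a function of $x$. Since $m_1\ne m_2$ and $v_1v_2$ is not constant, $E_1'$ is non-constant for at least one choice of the signs of $v_1,v_2$. If $A_1\ne A_2$, this holds for every choice, because $v_1v_2$ is then not a polynomial in $x$. In that case $x,v_1,v_2$ are also linearly independent functions of $x$, since $v_1$ and $v_2$ have different branch points.
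\end{remark}

\subsection{The classical branching dynamics}

By the implicit function theorem, a branch persists when its starting point is moved slightly. Its collision times and its end point depend analytically on the starting point. Countably many such \emph{analytic families}, each defined on a ball, contain all the branches of a given duration. In each family, $z\mapsto z_\gamma$ is a local diffeomorphism which preserves Lebesgue measure, because $\Phi^t$ does so and a reflection preserves the flux through the wall.

\begin{lemma}\label{l:bad}
Let $K_E:=\{h\le E\}$. For each $0<\delta\le1$ there is a compact $G$-invariant set $B_\delta\subset K_E$, with $|B_\delta|\le C_E\,\delta^2$, which contains the points of $K_E$ on the walls and has the following property. If $z\in K_E\setminus B_\delta$, then $\Gamma_\delta(z)$ consists either of one branch with no collision, or of the branches given by all the allowed choices at a single collision. In particular $(P_\delta1)(z)=1$.
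\end{lemma}

\begin{proof}
Let $L$ bound all relative velocities and relative accelerations on $K_E$. Let $B_\delta$ consist of the points $z\in K_E$ for which one of the following holds:
\begin{itemize}
\item $|q_j-q_k|\le L\delta$ for two different pairs;
\item $|q_j-q_k|\le L\delta$ and $|v_j-v_k|\le L\delta$ for some pair;
\item $z$ or $\Phi^\delta z$ lies on a wall.
\end{itemize}
The bound on $|B_\delta|$ is clear. Starting outside $B_\delta$, at most one pair can meet within time $\delta$. Its relative speed is unchanged by a reflection and cannot vanish in this time. So it meets at most once, transversally, and not at time $0$ or $\delta$. Finally, $|\rr|^2+|\tc|^2=1$ and $|\tc\pm\rr|=1$.
\end{proof}

\begin{proposition}\label{p:markov}
The operators $P_t$, with $P_0$ the identity, form a semigroup of positive contractions on $L^1$, $L^2$ and $L^\infty$. They satisfy $P_t1=P_t^*1=1$ almost everywhere and commute with multiplication by functions of $h$.
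\end{proposition}

\begin{proof}
The choices along the branches form a binary tree, so $P_t1\le1$. Energy is conserved along each branch. The time reversal of a branch is a branch with the same $|\am_\gamma|$. Changing variables from $z$ to $z_\gamma$ therefore gives $P_t^*=\mathcal TP_t\mathcal T$, where $(\mathcal Tf)(q,p):=f(q,-p)$. Hence $P_t^*1\le1$, and $P_t$ is a contraction on the three spaces.

In an analytic family, each collision time decreases at unit speed when $z$ moves along $\Phi$. So only a null set of points $z$ have a branch with a collision at a prescribed time. This gives the semigroup law.

Let $\delta:=t/J$ with $J$ a large integer. By Lemma \ref{l:bad}, $1_{K_E}-P_\delta1_{K_E}\le1_{B_\delta}$. Therefore
\[
\int(1_{K_E}-P_t1_{K_E})\le\sum_{k=0}^{J-1}\int P_{k\delta}1_{B_\delta}\le C_E\,t\,\delta\,.
\]
Letting $J\to\infty$, we get $P_t1=1$. Time reversal gives $P_t^*1=1$.
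\end{proof}

\subsection{Mixing of the classical dynamics}

Notice that $\bar f\circ h$ is the orthogonal projection of $f\in L^2(\RE^{2N})$ onto the functions of $h$.

\begin{proposition}\label{p:mix}
For every $f\in L^2(\RE^{2N})$, $P_tf$ converges weakly to $\bar f\circ h$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Both $P_t$ and $P_t^*$ fix the functions of $h$. It thus suffices to show that every weak limit point $u=\lim P_{t_n}f$, $t_n\to\infty$, is a function of $h$.

We begin with an argument of Foguel \cite{Fog}. Since $\|P_tf\|$ is non-increasing, for each $\tau>0$ we have
\[
\langle P_{t_n}f,(1-P_\tau^*P_\tau)P_{t_n}f\rangle\to0\,.
\]
As $1-P_\tau^*P_\tau\ge0$, it follows that $\|P_\tau u\|=\|u\|$, that is, $\int(P_\tau|u|^2-|P_\tau u|^2)=0$. No amplitude vanishes. So, for almost every $z$, the value $u(z_\gamma)$ is the same for all $\gamma\in\Gamma_\tau(z)$.

Fix two particles of different species, with wall $\Sigma$ and reflection map $R$. The maps $(r,z)\mapsto\Phi^rz$ and $(r,z)\mapsto\Phi^rRz$ are local diffeomorphisms on $\RE\times\Sigma$, away from a null set. Almost every orbit of $\Phi$ meets the walls transversally and one at a time. We may therefore compare the branch with no reflection and the branch reflected only at $z\in\Sigma$. Taking all integer values of $\tau$, we get
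\begin{equation}\label{inv}
u(\Phi^rRz)=u(\Phi^rz)\qquad\text{for almost all }(r,z)\in(0,\infty)\times\Sigma\,.
\end{equation}

The functions satisfying \eqref{inv} form a closed subspace of $L^2$, invariant under composition with $\Phi^r$, $r\ge0$. By (A2) the $\Omega_s$ are linearly independent over $\QQ$. By Kronecker's theorem, the subspace is then invariant under the whole torus which rotates the $\zeta_j$ of each species by an independent angle. By Fubini's theorem, \eqref{inv} holds with $\Phi^r$ replaced by almost every element of this torus.

Label the two particles $1$ and $2$. For almost all values of the other variables, $F:=u(\cdot,\cdot,\dots)\in L^2(\CO^2)$ satisfies
\[
F(e^{i\theta_1}\zeta_1',e^{i\theta_2}\zeta_2')=F(e^{i\theta_1}\zeta_1,e^{i\theta_2}\zeta_2)\qquad\text{for almost all }(x,v_1,v_2,\theta_1,\theta_2)\,,
\]
where $\zeta_l=x+iv_l/\omega_l$ and $\zeta_l'=x+iv_l'/\omega_l$. Expand $F=\sum_{k\in\mathbb Z^2}F_k(E_1,E_2)\,e^{ik\cdot\arg\zeta}$. Then, almost everywhere,
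\begin{equation}\label{modes}
F_k(E_1',E_2')\,e^{ik\cdot(\arg\zeta'-\arg\zeta)}=F_k(E_1,E_2)\,.
\end{equation}

Suppose that $F_k\ne0$. Reversing both velocities preserves the energies and conjugates the exponential in \eqref{modes}. So this exponential is real on a set of positive measure. By analyticity, it is constant on one of the half-spaces $\pm x>0$. Differentiating in $v_2$ at $v_1=v_2=v$, we obtain
\[
\frac{k_1\mu_1\omega_1}{\omega_1^2x^2+v^2}=\frac{k_2\mu_2\omega_2}{\omega_2^2x^2+v^2}
\]
on that half-space. Since $\omega_1\ne\omega_2$, this forces $k=0$.

Now regard $F_0$ as a function of $e:=E_1+E_2$ and $E_1$, on the region $0<E_1<e$. By Remark \ref{r:nonconst}, each point of this region comes from a collision near which $(e,E_1,E_1')$ are local coordinates. Hence $F_0(e,E_1)=F_0(e,E_1')$ almost everywhere on a product neighbourhood. Thus $\partial_{E_1}F_0=0$ in the sense of distributions, and $F$ depends only on $E_1+E_2$.

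In the variables $\sqrt{m_j}\,\omega_j\zeta_j$, we have shown that $u$ is invariant under the group $SO(4)$ of each pair of different species. As in Kac's model \cite{Kac}, these groups generate $SO(2N)$, because such pairs connect all the particles. So $u$ is a function of $h$.
\end{proof}

\subsection{Absence of recombination}

\begin{proposition}\label{p:norec}
Let $t>0$. For almost every $z$, if $\gamma,\gamma'\in\Gamma_t(z)$ and $z_{\gamma'}\in Gz_\gamma$, then $\gamma=\gamma'$.
\end{proposition}

We use the following case of Ax's theorem \cite[Th.~3]{Ax}. Transcendence degrees are over $\CO$.

\begin{theorem}[Ax]\label{t:ax}
Let $f_1,\dots,f_r$ be complex-valued real-analytic functions on a ball of $\RE^D$, linearly independent over $\QQ$ modulo constants. Then
\[
\td\CO(f_1,\dots,f_r,e^{f_1},\dots,e^{f_r})\ge r+\operatorname{rank}(\partial_jf_l)\,.
\]
\end{theorem}

Suppose in addition that every $f_l$ is a linear combination of $1$ and of $n$ given functions. Then, with $z=(z_1,\dots,z_D)$ the coordinates,
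\begin{equation}\label{ax}
\td\CO(z,e^{f_1},\dots,e^{f_r})\ge D+r-n\,.
\end{equation}
Indeed, adjoin the functions $c_jz_j$ to the $f_l$. The non-zero constants $c_j$ can be chosen so that the family remains independent, since at each step only countably many values are excluded. Theorem \ref{t:ax} gives the lower bound $r+2D$. Removing the $e^{c_jz_j}$ and the $f_l$ lowers the degree by at most $D+n$.

Consider now two analytic families $\gamma,\gamma'$ on the same ball $U$. Between its reflections, particle $j$ moves as $\zeta_j(\tau)=w\,e^{-i\omega_j\tau}$. We call the analytic function $w:U\to\CO$ its \emph{phasor}. Between two collisions of a family, the $N$ phasors are local coordinates on $U$. Hence:
\begin{equation}\label{sub}
\text{the incoming phasors of a reflection define a submersion }U\to\CO^2.
\end{equation}
A reflection at time $\tau$ is described by \eqref{refl} and
\begin{equation}\label{update}
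\begin{gathered}
x=\Re(w_1e^{-i\omega_1\tau})=\Re(w_2e^{-i\omega_2\tau})\,,\qquad v_l=\omega_l\Im(w_le^{-i\omega_l\tau})\,,\\
w_l'=w_l+i\,\frac{v_l'-v_l}{\omega_l}\,e^{i\omega_l\tau}\,.
\end{gathered}
\end{equation}

An \emph{event} is a reflection of $\gamma$ or of $\gamma'$. Two reflections count as the same event if they have the same time function and the same incoming species and phasors. After shrinking $U$, we can number the events so that their times satisfy $t_1\le t_2\le\cdots$ on $U$.

We introduce a finite set of formal objects called \emph{lines}: one initial line for each particle, and two \emph{outputs} for each event. Each line $\ell$ has a species and a phasor $w_\ell$. For each event we choose a reflection representing it. The two particles entering that reflection determine two lines, the \emph{inputs} of the event. An input is an initial line or an output of a strictly earlier event.

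Shrinking $U$ again, we may assume that no phasor vanishes and that, at every event,
\begin{equation}\label{generic}
|w_1|\ne|w_2|\,,\qquad v_1v_2\ne0\,.
\end{equation}
This follows from \eqref{sub}, since $(w_1,w_2)\mapsto(\tau,x,v_1,v_2)$ is a local diffeomorphism at a transversal collision.

\begin{lemma}\label{l:indep}
The times of the events are linearly independent over $\RE$ modulo constants. Different lines have different functions $|w_\ell|$.
\end{lemma}

\begin{proof}
We argue by induction. Assume that $t_1,\dots,t_n$ are linearly independent modulo constants, where $n\ge0$. Let $\mathcal L_n$ consist of the initial lines and the outputs of the events $1,\dots,n$.

\smallskip
\emph{Step 1: independent phases.} For $a\le n$ and each species $s$, introduce a real variable $\theta_{as}$ in place of $\Omega_st_a$. Using \eqref{update} recursively, we extend the phasors of $\mathcal L_n$ to functions of $(z,\theta)$. They and their conjugates are polynomials in $z$ and the $e^{\pm i\theta_{as}}$.

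For each $a\le n$ impose the collision equation, namely the equality of the two real parts in \eqref{update}, and call their common value $x_a$. By \eqref{generic}, near a point with $\theta_{as}=\Omega_st_a(z)$ these equations define a connected analytic manifold $X$. Its coordinates are $z$, the positions $x_a$, and the \emph{spectator} phases $\theta_{as}$, for which $s$ is not one of the two species of $a$. Spectator phases enter no phasor. Changing $x_a$ does not affect the initial lines, nor the phases and outputs of the events numbered before $a$. We take $X$ so small that the phasors do not vanish and \eqref{generic} holds on it. The points of $X$ with $\theta_{as}=\Omega_st_a(z)$ form the \emph{physical locus}.

\smallskip
\emph{Step 2: the functions $\log|w_\ell|$, $\ell\in\mathcal L_n$, are linearly independent on $X$ modulo constants.} Suppose that a non-trivial combination of them is constant. It cannot involve only initial lines. Let $a$ be the last event with an output occurring in it, and vary $x_a$. The two outputs have energies $E_1'$ and $e-E_1'$, where $e$ is fixed and, by Remark \ref{r:nonconst}, $E_1'$ is not constant. But no non-trivial combination of $\log E_1'$ and $\log(e-E_1')$ is constant on an interval. This is a contradiction.

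\smallskip
\emph{Step 3: if a polynomial in $z$ and the $e^{\pm i\theta_{as}/d}$, $d\in\mathbb N$, vanishes on the physical locus, then it vanishes on $X$.} The restrictions of these polynomials to $X$ form a finitely generated integral domain. Its transcendence degree is at most $2N+nS-n$, since the collision equation of $a$ makes one of its exponentials algebraic over $z$, the other one, and the earlier ones. The $nS$ functions $i\Omega_st_a$ are linearly independent over $\QQ$ modulo constants. So \eqref{ax} shows that the restrictions to the physical locus have transcendence degree at least $2N+nS-n$. A quotient by a non-zero prime ideal has strictly smaller transcendence degree. Hence restriction from $X$ to the physical locus is injective, and the field
\[
\mathbb K:=\CO\big(z,\ e^{i\Omega_st_a}\ (a\le n,\ s\le S)\big)
\]
of functions on $U$ has transcendence degree exactly $2N+nS-n$.

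\smallskip
Steps 2 and 3, applied to $|w_\ell|^2-|w_{\ell'}|^2$, prove the second claim of the lemma for $\mathcal L_n$. It remains to carry out the induction step. Let $b:=n+1$ be the next event, with inputs $\ell_1,\ell_2\in\mathcal L_n$ of species $s_1\ne s_2$. Suppose, for a contradiction, that
\[
t_b=c_0+\sum_{a\le n}c_a\,t_a\,,\qquad c_0,c_a\in\RE\,.
\]

\emph{Step 4: the numbers $c_a$, $1\le a\le n$, are rational.} Let $W$ be the rational vector space spanned by the real constants and the $\Omega_st_a$, $a\le n$. Let $r$ be the dimension of the span of $\Omega_{s_1}t_b$ and $\Omega_{s_2}t_b$ modulo $W$. By \eqref{ax} and Step 3, the exponentials of $r$ such functions, independent modulo $W$ and multiplied by $i$, are algebraically independent over $\mathbb K$. The collision equation of $b$ excludes $r=2$.

Suppose that $r=1$. Up to exchanging the indices, we can write $\Omega_{s_1}t_b=d\,\tau$ and $\Omega_{s_2}t_b=d'\tau+\varphi$, with integers $d\ge1$ and $d'$, with $\varphi\in W$, and with $\xi:=e^{i\tau}$ transcendental over $\mathbb K$. The collision equation reads
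\[
w_{\ell_1}\xi^{-d}+\overline{w_{\ell_1}}\,\xi^{d}=w_{\ell_2}e^{-i\varphi}\xi^{-d'}+\overline{w_{\ell_2}}\,e^{i\varphi}\xi^{d'}.
\]
Its coefficients are algebraic over $\mathbb K$, so it is an identity of Laurent polynomials. This forces $d'=\pm d$ and $|w_{\ell_1}|=|w_{\ell_2}|$, contrary to \eqref{generic}.

Thus $r=0$. For each $a$ we then have $c_a\Omega_{s_1}=L_1(\Omega)$ and $c_a\Omega_{s_2}=L_2(\Omega)$, with rational linear forms $L_1,L_2$. By (A2), the equality $\Omega_{s_2}L_1(\Omega)=\Omega_{s_1}L_2(\Omega)$ is an identity of polynomials. So $L_1$ is a rational multiple of $\Omega_{s_1}$, and $c_a\in\QQ$.

\smallskip
\emph{Step 5: moving one collision point to infinity.} On $X$ define
\[
\Theta_l:=c_0\Omega_{s_l}+\sum_{a\le n}c_a\theta_{as_l}\,,\qquad Y_l:=\Re\big(w_{\ell_l}e^{-i\Theta_l}\big)\,,\qquad B_l:=|w_{\ell_l}|\,,\qquad l=1,2\,.
\]
By Steps 3 and 4, the collision equation $Y_1=Y_2$ holds on all of $X$.

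Let $a$ be the last event such that $c_a\ne0$ or an output of $a$ is an input of $b$. Such an event exists, since otherwise $Y_1=Y_2$ would be a non-trivial linear equation for $z$. Put $c:=c_a$. If $c\ne0$, the species of $a$ are $s_1$ and $s_2$. Otherwise some $\theta_{as_l}$ would be a spectator phase on which exactly one of $Y_1,Y_2$ depends.

Label the inputs of $a$ so that input $l$ has species $s_l$ whenever $s_l$ is a species of $a$. From now on $w_l$, $A_l=|w_l|$, $\omega_l$, $v_l$, $v_l'$ refer to the event $a$. We vary $x:=x_a$ and keep the other coordinates of $X$ fixed. Let $\vartheta_l$ be the phase of event $a$ for the species of input $l$, minus $\arg w_l$. Then
\[
x=A_l\cos\vartheta_l\,,\qquad v_l=-\omega_lA_l\sin\vartheta_l\,.
\]
By \eqref{update} and the choice of $a$, there are real $\varphi_l$, independent of $x$, such that
\begin{align}
Y_l&=B_l\cos(c\vartheta_l+\varphi_l)&&\text{if $\ell_l$ is not an output of $a$,}\label{Y0}\\
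Y_l&=A_l\cos(c\vartheta_l+\varphi_l)+\frac{v_l'-v_l}{\omega_l}\,\sin\big((c-1)\vartheta_l+\varphi_l\big)&&\text{if it is.}\label{Y1}
\end{align}
In \eqref{Y0}, $B_l$ does not depend on $x$.

We continue the identity $Y_1=Y_2$ analytically in $x$. The branch points $\pm A_1,\pm A_2$ are distinct. So we can let $x\to\infty$ on a sheet where $v_l\sim i\omega_lx$, and hence $e^{i\vartheta_l}\sim2x/A_l$, for both $l$. Since $c$ and $\varphi_l$ are real, we obtain
\begin{align*}
|Y_l|&\sim\tfrac12\,B_l\,(2|x|/A_l)^{|c|}&&\text{in case \eqref{Y0}, if }c\ne0\,,\\
|Y_l|&\sim\kappa_l\,|x|\,(2|x|/A_l)^{|c-1|}&&\text{in case \eqref{Y1}, if }c\ne1\,.
\end{align*}
Here the constants
\[
\kappa_l=\frac{m_1\omega_1+m_2\omega_2}{(m_1+m_2)\,\omega_l}\quad(c>1)\,,\qquad\kappa_l=\frac{\mu_l\,|\omega_1-\omega_2|}{2\,\omega_l}\quad(c<1)
\]
are positive. The comparison of growth rates can be made at every point of $X$. There are three cases.
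\begin{itemize}
\item Both inputs of $b$ are outputs of $a$. If $c\ne1$, then $A_1/A_2$ is constant on $X$, contrary to Step 2. So $c=1$.
\item Exactly one of them, say $\ell_1$, is an output of $a$. If $c<1$, then $Y_1$ grows faster than $Y_2$. If $c>1$, then $A_1^{1-c}$ is a constant multiple of $B_2A_2^{-c}$. This contradicts Step 2, since $A_1$ is the only modulus of species $s_1$ in this relation. So $c=1$.
\item Neither is an output of $a$. Then $c\ne0$ and $B_1A_1^{-|c|}=B_2A_2^{-|c|}$. By Step 2, $c=\pm1$ and the events $a$ and $b$ have the same inputs.
\end{itemize}

For the values of $c$ that remain, \eqref{Y0} and \eqref{Y1} become, respectively,
\[
Y_l=\frac{B_l}{A_l}\Big(x\cos\varphi_l+c\,\frac{v_l}{\omega_l}\sin\varphi_l\Big)\,,\qquad Y_l=x\cos\varphi_l+\frac{v_l'}{\omega_l}\sin\varphi_l\,.
\]
By Remark \ref{r:nonconst}, Eq.~\eqref{refl} and $\mu_l\ne1$, the function $x$ and the two velocities occurring in $Y_1$ and $Y_2$ are linearly independent. Hence $\varphi_1,\varphi_2\in\pi\mathbb Z$. In the second case the coefficient of $x$ then gives $B_2=A_2$, so that $\ell_2$ is an input of $a$, by Step 2. In all three cases we may therefore take $\varphi_l=\Theta_l-\arg w_l-c\vartheta_l$.

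We now return to the physical locus. If $c=1$, both numbers $\varphi_l=\omega_l(t_b-t_a)$ lie in $\pi\mathbb Z$. Since $\omega_1/\omega_2$ is irrational, $t_b=t_a$. In the first two cases this is impossible, because an output of $a$ enters $b$ and so $t_a<t_b$. In the third case it says that $a$ and $b$ are the same event.

If $c=-1$, both functions $\varphi_l=\omega_l(t_a+t_b)-2\arg w_l$ are constant. Then $\omega_1^{-1}\arg w_1-\omega_2^{-1}\arg w_2$ is constant, contrary to \eqref{sub}. This completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:norec}]
By countability, it suffices to consider two analytic families on the same ball and one $\pi\in G$. The set where $z_{\gamma'}=\pi z_\gamma$ is either null or the whole ball. In the second case, shrink the ball as above. By Lemma \ref{l:indep} a line is determined by its phasor, so the two families end with the same set of lines.

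All the events of a family are recovered from its final lines, by passing repeatedly from a line to the event that produced it and from an event to its inputs. So the two families have the same events, and in particular the same reflection times. A branch is determined by its starting point and its reflection times. Thus the families coincide on the smaller ball and, by analyticity, on the original one.
\end{proof}

\section{Semi-classical limit of $N$-body Hamiltonians with delta potentials}

\subsection{The quantum Hamiltonian and Gaussian states}

Let $0<\hbar\le1$. The trace of $\psi\in H^1(\RE^N)$ on a hyperplane has squared $L^2$ norm at most $C\|\psi\|\,\|\nabla\psi\|$. Hence \eqref{H} defines a closed form on the form domain of $\HH_0$, and
\begin{equation}\label{form}
\tfrac12\,\HH_0-C\le\HH\le2\,\HH_0+C
\end{equation}
with $C$ independent of $\hbar$. The operator $\HH$ commutes with $\Pi$. By the min-max principle its spectrum is discrete, with $O(\hbar^{-N})$ eigenvalues below any fixed energy.

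The map $(\mathcal B\psi)(z):=(2\pi\hbar)^{-N/2}\langle\psi_z,\psi\rangle$ is an isometry into $L^2(\RE^{2N})$, and $\Op(f)=\mathcal B^*f\mathcal B$. So $\Op$ preserves positivity, $\|\Op(f)\|\le\sup|f|$, and the trace norm satisfies $\|\Op(f)\|_1\le(2\pi\hbar)^{-N}\int|f|$. If $f$ is $G$-invariant, $\Op(f)$ commutes with $\Pi$.

The function $|\mathcal B\psi_{z,M}|^2$ is a Gaussian density of width $O(\sqrt\hbar\,)$ centred at $z$. Therefore, for bounded continuous $f$,
\begin{equation}\label{conc}
\big\|(\Op(f)-f(z))\,\psi_{z,M}\big\|\to0\qquad(\hbar\to0)\,.
\end{equation}
In particular, Gaussian states with different centres are asymptotically orthogonal. It follows that
\begin{equation}\label{orth}
\|\Psi_{z,M}\|\to1\ \text{ if $z$ lies on no wall,}\qquad\langle\Psi_{z,M},\Psi_{z',M'}\rangle\to0\ \text{ if }z'\notin Gz\,.
\end{equation}

\subsection{Evolution of a Gaussian state through a collision}\label{ss:coll}

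In the coordinates $\sqrt{m_j}\,x_j$ we have $\HH_0=-\frac{\hbar^2}2\Delta+V$, with $V$ quadratic. Given a wall $\Sigma_{jk}$, we rotate these coordinates into $y=(y_1,y')$, so that the wall is $y_1=0$. Its potential becomes $\hbar\,b\,\delta(y_1)$, where $b=g_{jk}\sqrt{\bar m}$ and $\bar m$ is the reduced mass. The normal momentum has modulus $|p_1|=\sqrt{\bar m}\,|v_j-v_k|$. An elastic reflection acts on the momentum by $R(y_1,y'):=(-y_1,y')$.

Consider a continuous, compactly supported function which vanishes near the other walls and is smooth up to $y_1=0$ on each side. Integration by parts shows that it belongs to the domain of $\HH$ provided that
\begin{equation}\label{jump}
\hbar\,\partial_1\psi(0_+,y')-\hbar\,\partial_1\psi(0_-,y')=2b\,\psi(0,y')\,.
\end{equation}
In that case $\HH$ acts on it as $\HH_0$ on each side.

Since $V$ is quadratic, $e^{-i\tau\HH_0/\hbar}$ maps Gaussian states to Gaussian states, up to a phase, and the centre $(y(\tau),p(\tau))$ follows $\Phi$. Up to a constant phase, such a \emph{Gaussian solution} has the form $\psi(\tau,y)=\hbar^{-N/4}a(\tau)\,e^{i\phi(\tau,y)/\hbar}$. Here $a$ and $\phi$ do not depend on $\hbar$, $\phi$ is quadratic in $y$, and, on bounded time intervals,
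\begin{equation}\label{HJ}
\partial_\tau\phi+\tfrac12\,\nabla\phi\cdot\nabla\phi+V=0\,,\qquad\Im\phi\ge c\,|y-y(\tau)|^2\,.
\end{equation}

Suppose that the centre $(y_*,p)$ at $\tau=0$ lies on the wall $y_1=0$ and on no other, and orient the axis so that $p_1>0$. Following the usual construction of reflected Gaussian beams \cite{Ral}, let $\psi^R$ be the Gaussian solution with
\begin{equation}\label{psiR}
\psi^R(0,y):=e^{i\kappa y_1^2/(2\hbar)}\,\psi(0,Ry)\,,\qquad\kappa:=\frac{2\,\partial_1V(y_*)}{p_1}\,.
\end{equation}
Its centre at $\tau=0$ is $(y_*,Rp)$. The state $\psi_\gamma$ of Theorem \ref{t:1} is obtained from $\psi_z$ by evolving with $\HH_0$ along $\gamma$ and applying \eqref{psiR} at each reflection.

\begin{lemma}\label{l:coll}
Let $\psi$ be a Gaussian solution.

{\rm(a)} If its centre meets no wall for $\tau_0\le\tau\le\tau_1$, then $\|U_{\tau_1-\tau_0}\psi(\tau_0)-\psi(\tau_1)\|\to0$ as $\hbar\to0$.

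{\rm(b)} In the situation of \eqref{psiR}, for every small enough fixed $\epsilon>0$,
\[
\big\|U_{2\epsilon}\,\psi(-\epsilon)-\tc\,\psi(\epsilon)-\rr\,\psi^R(\epsilon)\big\|\le C\hbar^{1/4}\,,
\]
where $\rr,\tc$ are given by \eqref{rt} with $g=g_{jk}$ and $v=v_j-v_k$.
\end{lemma}

\begin{proof}
For (a), multiply $\psi$ by a smooth cut-off which equals one near the path of $y(\tau)$ and vanishes near the walls. The result lies in the domain of $\HH$ and solves the Schr\"odinger equation up to $O(e^{-c/\hbar})$. Duhamel's formula gives the claim.

For (b), choose $\epsilon$ so that, for $|\tau|\le\epsilon$, the centres of $\psi$ and $\psi^R$ meet a wall only at $\tau=0$. Let $\phi^R$ be the phase of $\psi^R$, and put $\varrho:=|\tau|+|y-y_*|$. By transversality and \eqref{HJ}, both $\Im\phi$ and $\Im\phi^R$ are at least $c\varrho^2$ on $y_1=0$.

We claim that $\phi^R-\phi=O(\varrho^3)$ on $y_1=0$. At $\tau=0$ and $y_1=0$ we have $\phi^R=\phi$ and $\nabla\phi^R=R\nabla\phi$. Hence $\partial_\tau\phi^R=\partial_\tau\phi$ there, by \eqref{HJ}. The same equation gives $\partial_\tau^2\phi=\nabla\phi\cdot(\nabla^2\phi\,\nabla\phi+\nabla V)$. So at $(0,y_*)$,
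\[
\partial_\tau^2(\phi^R-\phi)=\kappa\,p_1^2-2p_1\,\partial_1V(y_*)=0\,,
\]
which proves the claim.

Put $u_-:=\psi+\rr\psi^R$ and $u_+:=\tc\psi$. On $y_1=0$ define
\[
f_0:=u_--u_+\,,\qquad f_1:=\hbar\,\partial_1(u_--u_+)+2b\,u_-\,.
\]
Fix $\eta\in C_c^\infty(\RE)$ equal to one near $0$. Let $u:=u_-$ for $y_1<0$, and
\[
u:=u_++\eta(y_1/\hbar)\Big(f_0+\frac{y_1}\hbar\,f_1\Big)\qquad\text{for }y_1>0\,.
\]
Then $u$ is continuous and satisfies \eqref{jump}.

Each $f_l$ has the form $\hbar^{-N/4}(k\,e^{i\phi/\hbar}+k^Re^{i\phi^R/\hbar})$, with smooth coefficients independent of $\hbar$. Moreover $k+k^R=0$ at $(0,y_*)$, because $\tc=1+\rr$ and $ip_1\rr=b\,(1+\rr)$. The functions $\hbar\,\partial_\tau f_l$ and $\hbar^2\Delta_{y'}f_l$ have the same form, up to terms with an extra factor $\hbar$, since the derivatives of the two phases in $(\tau,y')$ agree at $(0,y_*)$. On bounded sets, all these functions are therefore bounded by
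\[
C\hbar^{-N/4}\Big(\hbar+\varrho+\frac{\varrho^3}\hbar\Big)\,e^{-c\varrho^2/\hbar}\le C\hbar^{1/2-N/4}\,e^{-c'\varrho^2/\hbar}\,.
\]

Let $\chi\in C_c^\infty$ equal one near the paths of the two centres and vanish near the other walls. Then $\chi u$ lies in the domain of $\HH$. The terms containing derivatives of $\chi$ are exponentially small. The functions $u_\pm$ solve the equation exactly, and the correction to $u_+$ is supported in a layer of width $O(\hbar)$. Integrating the last bound over this layer, we get
\[
\big\|(i\hbar\,\partial_\tau-\HH)(\chi u)\big\|\le C\hbar^{3/4}\,e^{-c\tau^2/\hbar}+Ce^{-c/\hbar}\,.
\]
By Duhamel's formula, $\|U_{2\epsilon}\,\chi u(-\epsilon)-\chi u(\epsilon)\|\le C\hbar^{-1}\hbar^{3/4}\hbar^{1/2}$. Up to exponentially small errors, $\chi u(-\epsilon)=\psi(-\epsilon)$ and $\chi u(\epsilon)=\tc\psi(\epsilon)+\rr\psi^R(\epsilon)$.
\end{proof}

\begin{remark}\label{r:like}
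For two identical particles, $R$ is their transposition and $V\circ R=V$. Then $\kappa=0$ and $\psi^R(\tau,y)=\psi(\tau,Ry)$. Hence $\Pi(\tc\psi+\rr\psi^R)=(\tc\pm\rr)\,\Pi\psi$, which is the factor used in $\am_\gamma$.
\end{remark}

\subsection{Proof of Theorem \ref{t:1}}\label{ss:p1}

\begin{proof}
The first statement is contained in Propositions \ref{p:markov} and \ref{p:norec}. To prove \eqref{main1}, we remove the bad points of Lemma \ref{l:bad} at each time step and estimate the resulting error in trace norm.

Choose $E$ with $K\subset K_E$, and let $\delta:=t/J\le1$. Take a $G$-invariant $\beta\in C_c(\RE^{2N})$ with $0\le\beta\le1$, $\beta=1$ on $B_\delta$, and $\int\beta\le C\delta^2$. Set
\[
\widetilde U:=\big(U_\delta\,(1-\Op(\beta))\big)^J.
\]
All the factors are contractions. By telescoping, $\|U_t-\widetilde U\|_1\le J\,\|\Op(\beta)\|_1\le C\delta\,(2\pi\hbar)^{-N}$, while $\|U_t-\widetilde U\|\le2$. Since $\mathcal B$ is an isometry, it follows that
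\begin{equation}\label{e1}
\int\big\|(U_t-\widetilde U)\Psi_z\big\|^2dz\le|G|\,(2\pi\hbar)^N\,\|U_t-\widetilde U\|_{HS}^2\le C\delta\,,
\end{equation}
with $C$ independent of $\hbar$ and $J$.

For $z\in K_E$ and $\gamma\in\Gamma_t(z)$, let
\[
\chi_\gamma:=\prod_{k=0}^{J-1}\big(1-\beta(\gamma(k\delta))\big)\,.
\]
If $\chi_\gamma\ne0$, then $\gamma$ has at most $J$ collisions. Apply \eqref{conc}, Lemmas \ref{l:bad} and \ref{l:coll}, and Remark \ref{r:like} at each of the $J$ steps. For every $z\in K_E$ and $n\ge J$, this gives
\begin{equation}\label{e2}
\Big\|\widetilde U\Psi_z-\sum_{\gamma\in\Gamma_t^n(z)}\chi_\gamma\,\am_\gamma\Psi_\gamma\Big\|\to0\qquad(\hbar\to0)\,.
\end{equation}
By Proposition \ref{p:norec} and \eqref{orth}, for almost every $z$,
\begin{equation}\label{e3}
\lim_{\hbar\to0}\Big\|\sum_{\gamma\in\Gamma_t^n(z)}(1-\chi_\gamma)\,\am_\gamma\Psi_\gamma\Big\|^2=\sum_{\gamma\in\Gamma_t^n(z)}(1-\chi_\gamma)^2|\am_\gamma|^2\le\sum_{k=0}^{J-1}(P_{k\delta}\beta)(z)\,.
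\end{equation}
The right-hand side has integral $J\int\beta\le C\delta$.

The set $\Gamma_t^n(z)$ has at most $2^n$ elements, so dominated convergence applies to \eqref{e2} and \eqref{e3} on $K$. Together with \eqref{e1}, this bounds the upper limit in $\hbar$ in \eqref{main1} by $Ct/J$, for all $n\ge J$. Since $J$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Corollary \ref{c:1}}\label{ss:pc}

\begin{proof}
By \eqref{conc}, \eqref{orth} and Proposition \ref{p:norec}, for almost every $z$ the expectation of $\Op(f)$ in the vector $\sum_{\Gamma_t^n(z)}\am_\gamma\Psi_\gamma$ tends to $\sum_{\Gamma_t^n(z)}|\am_\gamma|^2f(z_\gamma)$ as $\hbar\to0$. This sum tends boundedly to $(P_tf)(z)$ as $n\to\infty$. Hence \eqref{main1} gives $f_t^\hbar\to P_tf$ in $L^1_{\rm loc}$.

Since $|f_t^\hbar|\le|G|\sup|f|$, the inner limit in \eqref{therm1} is $\int\rho\,P_tf$. Proposition \ref{p:mix} gives \eqref{therm1} for $\rho\in L^1\cap L^2$, and the general case follows by density. By the mean ergodic theorem, $T^{-1}\int_0^TP_tf\,dt$ converges in $L^2$. Its limit is $\bar f\circ h$, by Proposition \ref{p:mix}. This proves \eqref{therm2}.
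\end{proof}

\subsection{Proof of Theorem \ref{t:2}}\label{ss:p2}

Write $\tr:=|G|\,(2\pi\hbar)^N\Tr_{\mathscr H}$. For a bounded operator $B$ on $\mathscr H$ and a $G$-invariant $f\in L^1$, the definition of $\Op$ gives
\begin{equation}\label{trace}
\tr\big(B\Op(f)\big)=\int f(z)\,\langle\Psi_z,B\Psi_z\rangle\,dz\,.
\end{equation}
If $B$ is of trace class, the same formula holds with $f=1$.

\begin{lemma}\label{l:weyl}
For real $F\in C_c(\RE)$, as $\hbar\to0$,
\[
\tr F(\HH)\to\int F(h(z))\,dz\,,\qquad\tr\big(F(\HH)-\Op(F\circ h)\big)^2\to0\,.
\]
\end{lemma}

\begin{proof}
Let $z$ lie on no wall, and let $\chi$ be a smooth cut-off which equals one near $q$ and vanishes near the walls. Then $\|(\HH-h(z))\chi\psi_z\|\to0$ and $\|\chi\psi_z-\psi_z\|\to0$. By the spectral theorem and \eqref{orth}, $\langle\Psi_z,F(\HH)\Psi_z\rangle\to F(h(z))$.

These functions of $z$ are uniformly bounded. They are also tight. Indeed, we have $\int|z|^2|\mathcal B\phi_n|^2dz\le C(\langle\phi_n,\HH_0\phi_n\rangle+1)$, so \eqref{form} gives
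\[
\int|z|^2\,\big|\langle\Psi_z,F(\HH)\Psi_z\rangle\big|\,dz\le C\hbar^N\sum_n|F(\lambda_n)|\,\big(\langle\phi_n,\HH_0\phi_n\rangle+1\big)\le C\,.
\]
This proves the first limit. For the second, expand the square. By the first limit, \eqref{trace} and \eqref{conc}, each of
\[
\tr F(\HH)^2,\qquad\tr\big(F(\HH)\Op(F\circ h)\big),\qquad\tr\Op(F\circ h)^2
\]
tends to $\int F(h(z))^2dz$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
The asymptotics of $\mathcal N_\hbar$ follows from Lemma \ref{l:weyl}, by approximating the indicator of $I$ from above and below.

We may assume that $f$ is real. The function $\bar f$ is continuous on $[0,\infty)$ and vanishes for large arguments. Extend it to a real $F\in C_c(\RE)$, and set
\[
B:=\Op(f)-F(\HH)\,,\qquad u:=f-\bar f\circ h\,,\qquad C_\hbar(t):=\tr\big(U_t^*BU_t\,B\big)\,.
\]
By Lemma \ref{l:weyl}, $\tr(B-\Op(u))^2\to0$. Hence, by \eqref{trace} and Corollary \ref{c:1},
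\[
C_\hbar(t)\to C(t):=\int u\,P_tu\qquad(t>0)\,.
\]
Also $C_\hbar(-t)=\overline{C_\hbar(t)}$, and $|C_\hbar(t)|\le C_\hbar(0)$ is bounded uniformly in $\hbar$. Since $\bar u=0$, Proposition \ref{p:mix} shows that $C(t)\to0$ as $t\to\infty$.

Let $B_{nl}:=\langle\phi_n,B\phi_l\rangle=\langle\phi_n,\Op(f)\phi_l\rangle-\delta_{nl}F(\lambda_n)$, and put $\operatorname{sinc}s:=s^{-1}\sin s$. For every $T>0$,
\[
|G|(2\pi\hbar)^N\sum_{n,l}|B_{nl}|^2\operatorname{sinc}^2\!\Big(\frac T2\Big(\frac{\lambda_n-\lambda_l}\hbar-\nu\Big)\Big)=\frac1T\int_{-T}^T\Big(1-\frac{|t|}T\Big)e^{-i\nu t}\,C_\hbar(t)\,dt\,.
\]
Letting $\hbar\to0$ at fixed $T$, we obtain
\[
\limsup_{\hbar\to0}\ |G|(2\pi\hbar)^N\!\!\sum_{|\lambda_n-\lambda_l-\hbar\nu|\le\hbar\eta_\hbar}\!\!|B_{nl}|^2\le\frac2T\int_0^T|C(t)|\,dt\,.
\]
The right-hand side tends to zero as $T\to\infty$. The terms with $n=l$, for $\nu=0$, give \eqref{QE}. The terms with $n\ne l$ give \eqref{QM}.
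\end{proof}

\end{document}
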